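\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[english]{babel}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\st}{\;:\;}
\newcommand{\de}{\mathrm{d}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Kbc}{\mathcal{K}b^c_J}
\newcommand{\Kbt}{\mathcal{K}b^t_J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Tamed almost-complex manifolds are semi-K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact almost-complex manifold of any dimension which is tamed by a symplectic form carries a semi-K\"ahler metric. In dimension four, this is Donaldson's ``tamed to compatible'' conjecture, which was recently settled and of which we obtain a short proof. More generally, we show that a compact almost-complex manifold is semi-K\"ahler as soon as it carries a closed, strictly positive current of bi-dimension $(1,1)$. The main tool is a regularization of positive currents which does not require integrability.
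\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
A symplectic form $\Omega$ \emph{tames} an almost-complex structure $J$ if it is positive on the $J$-lines, and it is \emph{compatible} with $J$ if it is also $J$-invariant. S. K. Donaldson asked in \cite{donaldson} whether, on a compact $4$-manifold, every tamed almost-complex structure admits a compatible symplectic form. For complex surfaces the answer is affirmative, see \cite{buchdahl, lamari, li-zhang, streets-tian}. In the non-integrable case, after the work of C. H. Taubes \cite{taubes} and of Q. Tan, H. Wang, J. Zhou and P. Zhu \cite{twzz}, an affirmative answer was given in the recent preprint \cite{openai}.

In dimension $2n\geq6$ the same statement is false, because the existence of a compatible symplectic form is obstructed even locally, see \cite{tomassini, bryant, lejmi}. For this reason, the higher-dimensional question is usually asked only for integrable structures, as in \cite{li-zhang, streets-tian}. However, the four-dimensional equation $\de\varphi=0$ for the fundamental form of a Hermitian metric has a second generalization, namely,
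$$ \de\left(\varphi^{n-1}\right)=0 \;. $$
Its solutions are the \emph{semi-K\"ahler} metrics, called \emph{balanced} in the integrable case \cite{michelsohn}. D. Angella and A. Tomassini introduced in \cite{angella-tomassini} the cone $\Kbc$ of the classes $[\varphi^{n-1}]$ and its tamed analogue $\Kbt$, and they studied them under the assumption that $\Kbc$ is non-empty. We prove that this assumption holds for every tamed structure. In this form, Donaldson's question has an affirmative answer in every dimension.

\medskip

{\noindent\bfseries Theorem \ref{thm:main}.}{\itshape\
Let $(M,J)$ be a compact almost-complex manifold of dimension $2n\geq4$, tamed by a symplectic form $\Omega$. Then $(M,J)$ admits a semi-K\"ahler form $\varphi$. Moreover, one can choose $\varphi$ in such a way that
$$ \varphi^{n-1}>\left(\Omega^{1,1}\right)^{n-1} \qquad\text{and}\qquad \int_M\varphi^{n-1}\wedge\Omega\;<\;\left(\frac{n}{n-1}\right)^{n-1}\int_M\Omega^n \;. $$
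}

\noindent No assumption is made on the Nijenhuis tensor or on the cohomology of $(M,J)$. For $n=2$, the existence statement is the theorem of \cite{openai}, which we do not use. For $n\geq3$, one can neither strengthen the conclusion to ``almost-K\"ahler'' nor weaken the hypothesis to $\Kbt\neq\varnothing$, see Example \ref{ex:sharp}.

In \S\ref{sec:currents}, we fix the notation and we construct potentials for $(1,1)$-currents. These potentials are $1$-forms rather than functions.

In \S\ref{sec:regularization}, we regularize positive currents of the form $T=\theta+(\de\gamma)^{1,1}$, with a loss of positivity controlled by the Lelong numbers. We borrow from C. O. Kiselman \cite{kiselman} and J.-P. Demailly \cite{demailly} the idea of treating the radius of the convolution as a further complex variable, and from \cite{demailly} the use of the Chern connection. When $J$ is not integrable, a convolution at scale $r$ produces an additional error, of order $1/r$, which pairs the Nijenhuis tensor with the anti-invariant part of $\de\gamma$. The new point is that this error can be cancelled if the kernel decays slowly enough (Lemma \ref{lemma:transport}). The Poisson kernel does.

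In \S\ref{sec:lelong}, we prove that a closed positive current of bi-dimension $(1,1)$ remains closed when one removes from it the set where $T$ has positive Lelong numbers. For a closed $T$ on a complex manifold, this follows from the theorems of Y.-T. Siu \cite{siu} and of H. Skoda and H. El Mir \cite{elmir}. Here, it comes from an energy estimate for the logarithm of the Lelong number. Splitting a current according to its density is a familiar step in dimension four, see, e.g., \cite{lamari}, and we claim no priority for it there.

In \S\ref{sec:cone}, we combine these results with the duality arguments of D. Sullivan \cite{sullivan}, of R. Harvey and H. B. Lawson \cite{harvey-lawson} and of M. L. Michelsohn \cite{michelsohn}. We show that \emph{a compact almost-complex manifold is semi-K\"ahler if and only if it carries a closed, strictly positive current of bi-dimension $(1,1)$} (Theorem \ref{thm:mass}). We deduce Theorem \ref{thm:main}, and we describe the cone $\Kbc$ by means of currents (Theorem \ref{thm:cone}).

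In \S\ref{sec:images}, we prove that being semi-K\"ahler descends along every surjective pseudo-holomorphic map. We also note that the failure of semi-continuity for $h^-_J$ found in \cite{angella-tomassini} cannot occur at a tamed structure.

\section{Forms and currents on almost-complex manifolds}\label{sec:currents}
Throughout the paper, $(M,J)$ is a compact connected almost-complex manifold of dimension $2n\geq4$, oriented by $J$. Forms and currents are real unless otherwise stated. For a $2$-form $\alpha$, we set $\alpha^{1,1}:=\frac12\left(\alpha+\alpha(J\cdot,J\cdot)\right)$, and we call $\alpha$ \emph{anti-invariant} if $\alpha^{1,1}=0$.

A $(1,1)$-form $\varphi$ is \emph{semi-positive} if $\varphi(\xi,J\xi)\geq0$ for every $\xi$, and \emph{Hermitian} if the inequality is strict for $\xi\neq0$. An $(n-1,n-1)$-form $\Phi$ is \emph{positive} if it is positive on the complex hyperplanes. Equivalently, at each point, $\varphi\wedge\Phi>0$ for every semi-positive $\varphi\neq0$. By linear algebra, the positive $(n-1,n-1)$-forms are exactly the $(n-1)$-th powers of the Hermitian forms, see \cite[pp.~279--280]{michelsohn}.

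\begin{defi}[{see \cite[\S2]{angella-tomassini}}]
A Hermitian form $\varphi$ is \emph{semi-K\"ahler} if $\de(\varphi^{n-1})=0$. The cone $\Kbc\subseteq H^{2n-2}_{dR}(M;\R)$ consists of the classes of the closed positive $(n-1,n-1)$-forms. The cone $\Kbt$ consists of the classes of the closed $(2n-2)$-forms whose $(n-1,n-1)$-component is positive.
\end{defi}

We denote by $\Zc$ the space of the smooth closed $(n-1,n-1)$-forms, and by $H^{(n-1,n-1)}_J(M)_\R$ its image in de Rham cohomology. As in \cite{li-zhang}, $H^-_J(M)$ is the space of the classes of the closed anti-invariant $2$-forms, and $h^-_J$ is its dimension.

Fix a Hermitian form $\omega$, with volume form $\de V=\omega^n/n!$. We use two kinds of currents.
\begin{itemize}
\item A \emph{$(1,1)$-current} $T$ is a $(1,1)$-form with distribution coefficients. It is \emph{positive} if $T(\Phi)\geq0$ for every positive $(n-1,n-1)$-form $\Phi$. In this case, its coefficients are measures dominated by the \emph{trace measure} $T\wedge\omega^{n-1}/(n-1)!$.
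\item A \emph{current of bi-dimension $(1,1)$} is a continuous functional $S$ on the smooth $2$-forms such that $S(\alpha)=S(\alpha^{1,1})$. It is \emph{closed} if it vanishes on the exact forms, and \emph{positive} if it is non-negative on the semi-positive forms. In the latter case, there is a finite positive measure $\sigma$ on the unit tangent bundle such that
\begin{equation}\label{eq:sigma}
S(\alpha)=\int\alpha(\xi,J\xi)\,\de\sigma(\xi) \;.
\end{equation}
We say that $S$ is \emph{strictly positive} if $S\geq c\,\omega^{n-1}$ for some $c>0$.
\end{itemize}

\begin{lemma}\label{lemma:potential}
There is a pseudo-differential operator $\mathcal{G}$ of order $-1$, from $(1,1)$-forms to $1$-forms, such that the following conditions on a $(1,1)$-current $U$ are equivalent:
\begin{enumerate}
\item[(i)] $U$ vanishes on $\Zc$;
\item[(ii)] $U=(\de\gamma)^{1,1}$ for some $1$-form $\gamma$ with distribution coefficients;
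\item[(iii)] $U=(\de\,\mathcal{G}U)^{1,1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We only have to prove that (i) implies (iii). Consider the operator
$$ D\gamma:=\left((\de\gamma)^{1,1},\,\de^*\gamma\right)\;,\qquad\text{with adjoint}\qquad D^*(\psi,f)=\de^*\psi+\de f \;. $$
Its symbol is injective. Indeed, suppose that $\zeta\wedge a\neq0$ and $\zeta\wedge a+J\zeta\wedge Ja=0$. Then the plane spanned by $\zeta$ and $a$ is $J$-invariant, so that $J\zeta\wedge Ja=\zeta\wedge a$, a contradiction. Hence, a covector $a$ in the kernel of the symbol at $\zeta\neq0$ is both proportional and orthogonal to $\zeta$.

Let $G$ be the Green operator of the elliptic operator $D^*D$. Set $\mathcal{G}:=G\,\de^*$ and $\Pi:=\mathrm{id}-DGD^*$. Then $\Pi$ is symmetric, it preserves smoothness, and $D^*\Pi=0$. If $(\psi,f)$ is smooth and $D^*(\psi,f)=0$, then $\de^*\psi=0$, since exact and co-exact forms are orthogonal; that is, $*\psi\in\Zc$. Therefore (i) gives $\Pi(U,0)=0$, which means that $(U,0)=D\,\mathcal{G}U$.
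\end{proof}

\begin{rem}\label{rem:annihilator}
The spaces $H^-_J(M)$ and $H^{(n-1,n-1)}_J(M)_\R$ are the annihilators of each other under the Poincar\'e pairing. They are orthogonal for reasons of type. Conversely, if a smooth closed $2$-form $Z$ vanishes on $\Zc$, then $Z-\de\,\mathcal{G}Z^{1,1}$ is a smooth anti-invariant representative of $[Z]$.
\end{rem}

\section{The regularization of positive currents}\label{sec:regularization}
In this section and in the next one, we fix a smooth $(1,1)$-form $\theta$ and a positive $(1,1)$-current
\begin{equation}\label{eq:T}
T=\theta+(\de\gamma)^{1,1}\geq0 \;,
\end{equation}
with trace measure $\tau$. By Lemma \ref{lemma:potential}, we may take $\gamma=\mathcal{G}(T-\theta)$. The kernel of an operator of order $-1$ is $O(\dist^{1-2n})$. Hence $\gamma\in L^1$ and, almost everywhere,
\begin{equation}\label{eq:gamma}
|\gamma(y)|\leq C\int_M\dist(y,y')^{1-2n}\,\de(\tau+V)(y') \;.
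\end{equation}
The positive constants $c$, $C$ and the symbols $O(\cdot)$ may depend on $(M,J,\omega,\theta,T)$, but never on the point $x\in M$ or on the radius $r\in(0,\frac12]$.

\subsection{The error terms}
For $0<t\leq1$ and $0<r\leq\frac12$, set
$$ m_t(x):=\int_M\frac{t\;\de(\tau+V)(y)}{(t+\dist(x,y))^{2n-1}}\;,\qquad
\Lambda_r(x):=r\int_r^1m_t(x)\,\frac{\de t}{t^2}\;,\qquad
\varepsilon_r(x):=r\int_r^1m_t(x)\,\frac{\de t}{t}\;. $$
The contribution of $V$ to $m_t$ lies between $ct$ and $Ct$. In particular,
\begin{equation}\label{eq:lower}
c\,r\leq\varepsilon_r\leq\Lambda_r \qquad\text{and}\qquad c\,r\log(1/r)\leq\Lambda_r \;.
\end{equation}

Let $\nabla$ be the Chern connection, that is, the Hermitian connection whose torsion has no $(1,1)$-component, see \cite{gauduchon}. We regard $T_xM$ as a complex vector space by means of $J$. Then
$$ \Tor=A+N \;, $$
where $A$ is complex-linear and $N$ is anti-linear in each of the two arguments; $N$ is a multiple of the Nijenhuis tensor.

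Let $\exp\colon TM\to M$ be the exponential map of $\nabla$. Choose $\delta>0$ such that each $\exp_x$ is an embedding on $\{|v|\leq3\delta\}$. There, $|v|$ and $\dist(x,\exp_xv)$ are comparable, and their ratio is $1+O(|v|)$. We identify $T_{\exp_xv}M$ with $T_xM$ by the parallel transport along $t\mapsto\exp_x(tv)$, which is a complex-linear isometry. For a $p$-form $\alpha$ and a smooth map $K\colon T_xM\to\wedge^pT_xM$ supported in $\{|v|\leq2\delta\}$, we write
$$ \langle\alpha,K\rangle:=\int_{T_xM}\alpha_{\exp_xv}\left(K(v)\right)\,\de v \;. $$
This also makes sense when $\alpha$ has distribution coefficients.

Set $\ell:=r+|v|$. We write $K=O_1(r^i\ell^j)$ to mean that $|K|\leq Cr^i\ell^j$ and $|\partial_vK|\leq Cr^i\ell^{j-1}$ on $\{|v|\leq2\delta\}$.

\begin{lemma}\label{lemma:errors}
Let $Y$ be a vector field and $K$ a bi-vector field on $T_xM$, both smooth and supported in $\{|v|\leq2\delta\}$.
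\begin{enumerate}
\item[(i)] If $Y=O(r\ell^{-2n})$, then $\langle\gamma,Y\rangle=O(\Lambda_r(x))$.
\item[(ii)] If $K=O_1(r\ell^{1-2n})$, then $\langle\de\gamma,K\rangle=O(\Lambda_r(x))$.
\item[(iii)] If $K=O_1(r\ell^{2-2n})$, then $\langle\de\gamma,K\rangle=O(\varepsilon_r(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:gamma}, we get $\int_{B(x,t)}|\gamma|\,\de V\leq C\,t^{2n-1}m_t(x)$. Hence, for $j\in\{2n-1,2n\}$,
$$ \int_M\frac{r\,|\gamma(y)|\,\de V(y)}{(r+\dist(x,y))^{j}}\;\leq\;Cr+Cr\int_r^1t^{-j-1}\int_{B(x,t)}|\gamma|\,\de V\,\de t\;\leq\;Cr+Cr\int_r^1t^{2n-j-2}\,m_t(x)\,\de t \;. $$
This is $O(\Lambda_r)$ for $j=2n$, which proves (i), and $O(\varepsilon_r)$ for $j=2n-1$. An integration by parts gives (ii) and (iii).
\end{proof}

\subsection{The transport of the Poisson kernel}
Set
$$ \rho(t):=c_n\,(1+t)^{-n-\frac12}\;,\qquad \rho_r(v):=r^{-2n}\rho\left(|v|^2/r^2\right)\;, $$
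with $c_n$ chosen so that $\int_{T_xM}\rho_r\,\de v=1$. Note that $\rho_r=O_1(r\ell^{-2n-1})$.

\begin{lemma}\label{lemma:transport}
There is a smooth function $k\colon TM\oplus TM\to\C$, complex-linear in its second argument, with the following properties. The vector fields
$$ B_{r,\xi}(v):=-N(v,\xi)+k(v/r,\xi)\,v $$
on $T_xM$ satisfy $\dive_v(\rho_rB_{r,\xi})=0$. For $|\xi|\leq1$, we have $k(v/r,\xi)=O_1(1)$ and $B_{r,\xi}=O_1(\ell)$, while $r\partial_rB$ and the horizontal covariant derivative of $B$ are $O(\ell)$.
\end{lemma}

\begin{proof}
Let $h$ be the Hermitian product on $T_xM$ which is linear in the first argument and whose real part is the metric. The function $q(v):=h(v,N(v,\xi))$ is a holomorphic quadratic polynomial in $v$, and it is complex-linear in $\xi$. Put $t=|v|^2$. An anti-linear map has zero real trace, and therefore
$$ \dive_v\left(\rho(t)\,N(v,\xi)\right)=2\,\rho'(t)\,\re q \;. $$
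On the other hand, for a real function $\phi$, we compute in unitary coordinates
$$ \dive_v\left(\phi(t)\,q\,v\right)=2\,\re\sum_j\frac{\partial}{\partial v_j}\left(\phi(t)\,q\,v_j\right)=2\left(t\,\phi'(t)+(n+2)\,\phi(t)\right)\re q \;. $$
The equation $t\phi'+(n+2)\phi=\rho'$ is solved by
$$ \phi(t):=\int_0^1y^{n+1}\rho'(yt)\,\de y \;. $$
We set $k(v,\xi):=q(v)\,\phi(t)/\rho(t)$. Then the divergence vanishes for $r=1$, and so for every $r$, because $B_{r,\xi}(v)=r\,B_{1,\xi}(v/r)$.

Since $1+yt\geq y(1+t)$, we have, for $j\geq0$,
$$ \left|\phi^{(j)}(t)\right|\leq C_j\,(1+t)^{-n-\frac32-j}\int_0^1y^{-\frac12}\,\de y \;. $$
Thus $|k|\leq C$ and $|\partial_vk|\leq C(1+|v|)^{-1}$. This gives the estimates in $v$ and $r$. The horizontal derivative of $B$ is obtained by replacing $N$ with $\nabla N$ in the same formulas.
\end{proof}

\begin{rem}
The slow decay of $\rho$ is what makes $k$ bounded. For a compactly supported kernel $\rho\geq0$, the function $\phi$ would be a non-zero multiple of $t^{-n-2}$ for large $t$, so that it would not even be supported where $\rho$ is.
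\end{rem}

Consider now
$$ \widehat M:=M\times\left\{s+\mathrm{i}\vartheta\in\C\st s\leq-\log2\right\}\;,\qquad r:=e^s\;, $$
with the product almost-complex structure, still denoted by $J$. Thus $J\partial_s=\partial_\vartheta$. We lift a tangent vector $\Xi=(\xi,z)\in T_xM\oplus\C$ to the total space of the pull-back of $TM$ to $\widehat M$, by setting
$$ X_\Xi:=\Xi^{\mathrm{hor}}+\left(B_{r,\xi}(v)+z\,v\right)^{\mathrm{vert}} \;, $$
where the horizontal lift is taken with respect to $\nabla$.

These lifts preserve the measures $\rho_r\,\de v$ on the fibres. Indeed, $\nabla$ is a metric connection, $\partial_s\rho_r+\dive_v(\rho_rv)=0$, $\dive_v(\rho_rJv)=0$, and Lemma \ref{lemma:transport} takes care of $B$. Hence, for a smooth function $F$ with compact support in the fibres,
\begin{equation}\label{eq:invariance}
\Xi\int F\,\rho_r\,\de v=\int(X_\Xi F)\,\rho_r\,\de v \;.
\end{equation}
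The curvature $\mathcal{R}(\Xi,\Xi'):=[X_\Xi,X_{\Xi'}]-X_{[\Xi,\Xi']}$ is vertical and tensorial. It is made of the curvature of $\nabla$ applied to $v$, of the derivatives of the vertical parts along $\widehat M$, and of their brackets. By Lemma \ref{lemma:transport}, for vectors of length at most $1$,
\begin{equation}\label{eq:curvature}
\mathcal{R}(\Xi,\Xi')=O(\ell)\;,\qquad\text{and moreover}\qquad\mathcal{R}(\partial_s,\partial_\vartheta)=0 \;.
\end{equation}

Let us compute $w_\Xi:=\de\exp(X_\Xi)$. A variation of the geodesic $\exp_x(tv)$ with parallel initial velocity, starting in the direction $\xi$, has a variation field $Y$ with $Y(0)=\xi$ and $\nabla_tY(0)=\Tor(v,\xi)$. Therefore
$$ \de\exp\left(\xi^{\mathrm{hor}}\right)=\xi+A(v,\xi)+N(v,\xi)+O(|v|^2) \;, $$
while $\de\exp=\mathrm{id}+O(|v|)$ on vertical vectors, with smooth remainders. The term $N(v,\xi)$ cancels with the one in $B_{r,\xi}$, and we get, for $|\Xi|\leq1$,
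\begin{equation}\label{eq:W}
w_\Xi=W_\Xi+O_1(\ell^2)\;,\qquad\text{where}\qquad W_\Xi:=\xi+A(v,\xi)+\left(k(v/r,\xi)+z\right)v \;.
\end{equation}
The point of the construction is that \emph{$W_\Xi$ is complex-linear in $\Xi$}.

Choose a smooth cut-off $\chi=\chi(|v|^2)$ with values in $[0,1]$, equal to $1$ for $|v|\leq\delta$ and to $0$ for $|v|\geq2\delta$. Define a smooth $1$-form $\Gamma$ and a smooth $2$-form $P$ on $\widehat M$ by
$$ \Gamma(\Xi):=\left\langle\gamma,\,\chi\rho_r\,w_\Xi\right\rangle\;,\qquad P(\Xi,\Xi'):=\left\langle T,\,\chi\rho_r\,W_\Xi\wedge W_{\Xi'}\right\rangle \;. $$
By complex-linearity, $P$ is a semi-positive $(1,1)$-form. Neither form depends on $\vartheta$, and we write
$$ \Gamma=\gamma_r+u_r\,\de s+\lambda_r\,\de\vartheta\;,\qquad p_r:=P\lfloor_{TM}\;,\qquad R_r:=P(\partial_s,\partial_\vartheta)\geq0 \;. $$
Here $\gamma_r$ is a $1$-form on $M$, and $u_r$, $\lambda_r$, $R_r$ are functions on $M$.

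\begin{prop}\label{prop:formula}
We have
\begin{equation}\label{eq:formula}
\theta+(\de\Gamma)^{1,1}=P+O(\Lambda_r)
\end{equation}
on $\widehat M$, and
\begin{equation}\label{eq:radial}
\partial_s\lambda_r=R_r+O(\varepsilon_r) \;.
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $\gamma$ is an arbitrary smooth form, and put $\tilde\gamma:=\chi\exp^*\gamma$. Then $\Gamma(\Xi)=\int\tilde\gamma(X_\Xi)\,\rho_r\,\de v$, and \eqref{eq:invariance} gives
$$ \de\Gamma(\Xi,\Xi')=\int\left(\de\tilde\gamma(X_\Xi,X_{\Xi'})+\tilde\gamma\left(\mathcal{R}(\Xi,\Xi')\right)\right)\rho_r\,\de v \;. $$
Both sides are pairings of $\gamma$ with smooth kernels, so this identity also holds for our $\gamma\in L^1$. The term containing $\de\chi$ is $O(r)$, because $\rho_r=O(r)$ on its support. Thus, for vectors of length at most $1$,
\begin{equation}\label{eq:dGamma}
\de\Gamma(\Xi,\Xi')=\left\langle\de\gamma,\,\chi\rho_r\,w_\Xi\wedge w_{\Xi'}\right\rangle+\left\langle\gamma,\,\chi\rho_r\,\de\exp\left(\mathcal{R}(\Xi,\Xi')\right)\right\rangle+O(r) \;.
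\end{equation}

Take $\Xi'=J\Xi$. The second term is $O(\Lambda_r)$, by \eqref{eq:curvature} and Lemma \ref{lemma:errors}(i). By \eqref{eq:W},
$$ \chi\rho_r\left(w_\Xi\wedge w_{J\Xi}-W_\Xi\wedge JW_\Xi\right)=O_1\left(r\ell^{1-2n}\right) \;, $$
so Lemma \ref{lemma:errors}(ii) allows us to replace $w_\Xi\wedge w_{J\Xi}$ with $W_\Xi\wedge JW_\Xi$. On the latter bi-vector, $\de\gamma$ agrees with $T-\theta$. Finally, since $W_\Xi=\xi+O(|v|)$,
$$ \left\langle\theta,\,\chi\rho_r\,W_\Xi\wedge JW_\Xi\right\rangle=\theta_x(\xi,J\xi)+O\left(r\log(1/r)\right) \;. $$
In view of \eqref{eq:lower}, this proves \eqref{eq:formula} on the pairs $(\Xi,J\Xi)$. The general case follows by polarization.

Take now $(\Xi,\Xi')=(\partial_s,\partial_\vartheta)$. The left-hand side of \eqref{eq:dGamma} is $\partial_s\lambda_r$, and the curvature term vanishes. Moreover, $w_{\partial_s}\wedge w_{\partial_\vartheta}=v\wedge Jv+O_1(\ell^3)$ and $\langle\theta,\chi\rho_r\,v\wedge Jv\rangle=O(r)$. Hence \eqref{eq:radial} follows from Lemma \ref{lemma:errors}(iii).
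\end{proof}

\begin{lemma}\label{lemma:mass}
We have $\displaystyle\liminf_{r\to0}\int_Mp_r\wedge\omega^{n-1}\geq T\left(\omega^{n-1}\right)$.
\end{lemma}

\begin{proof}
By positivity, we may discard the region $|v|>\sqrt r$ in the definition of $p_r$. On the rest, the complex-linear map $\xi\mapsto W_{(\xi,0)}$ is $\mathrm{id}+O(\sqrt r)$, and $\de v=(1+O(\sqrt r))\,\de V$. Therefore
$$ \tr p_r(x)\geq\left(1-C\sqrt r\right)\int_{\{|\exp_x^{-1}y|\leq\sqrt r\}}\rho_r\left(\exp_x^{-1}y\right)\de\tau(y) \;. $$
Integrate in $x$ and use Fubini's theorem. Since $|\exp_x^{-1}y|=(1+O(\sqrt r))\dist(x,y)$ on this region, the integral of the kernel with respect to $x$ tends to $1$, uniformly in $y$.
\end{proof}

\subsection{The Lelong numbers}
Up to a constant factor, the limit of $\lambda_r$ plays the role of the Lelong number of $T$.

\begin{prop}\label{prop:lelong}
\begin{enumerate}
\item[(i)] The functions $\lambda_r$ and $\Lambda_r$ are uniformly bounded, and $\lambda_r\geq-Cr\log(1/r)$.
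\item[(ii)] For every $x\in M$, we have $\int_{-\infty}^{-\log2}R_{e^s}(x)\,\de s\leq C$.
\item[(iii)] For every $x\in M$, the limit $\lambda(x):=\lim_{r\to0}\lambda_r(x)\geq0$ exists, and $\limsup_{r\to0}\Lambda_r(x)\leq C\lambda(x)$.
\item[(iv)] The Borel set $E:=\{\lambda>0\}$ has $\sigma$-finite $(2n-2)$-dimensional Hausdorff measure. In particular, $V(E)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We first compare $\lambda_r$ with $m_r$. Set
$$ \kappa(v):=\int_{|v|^2}^\infty\chi(t)\,r^{-2n}\rho(t/r^2)\,\de t \;. $$
This function is supported in $\{|v|\leq2\delta\}$, and its gradient is $-2\chi\rho_r\,v$. We have $\kappa=O_1(r\ell^{1-2n})$, and $\kappa\geq c\,r\ell^{1-2n}$ where $\ell\leq\delta/2$. Let $e_1,\ldots,e_n$ be a unitary basis of $T_xM$. An integration by parts in $T_xM$ gives
$$ 2\lambda_r(x)=2\int\chi\rho_r\,(\exp_x^*\gamma)(Jv)\,\de v=\int\kappa\,\sum_j(\exp_x^*\de\gamma)(e_j,Je_j)\,\de v \;. $$
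Since $\de\exp_x=\mathrm{id}+O_1(\ell)$, by Lemma \ref{lemma:errors}(iii) the last integral equals $\langle T-\theta,\,\kappa\sum_je_j\wedge Je_j\rangle+O(\varepsilon_r)$. The contributions to $m_r$ of $V$ and of the region $\ell\geq\delta/2$ are $O(r)$, and so is the term containing $\theta$. Hence
\begin{equation}\label{eq:comparison}
c\,m_r-C\varepsilon_r\leq\lambda_r\leq C\,m_r+C\varepsilon_r \;.
\end{equation}

Put $\overline m(r):=\sup\{m_t(x)\st x\in M,\ r\leq t\leq1\}$, which is finite for $r>0$. For $r\leq t\leq\frac12$, we have $\varepsilon_t\leq\overline m(r)\,t\log(1/t)$. Let $r\leq t\leq r_0\leq\frac14$. By \eqref{eq:comparison}, by \eqref{eq:radial} and since $R\geq0$,
$$ c\,m_t\;\leq\;\lambda_{r_0}+C\varepsilon_t+C\int_t^{r_0}\varepsilon_{t'}\,\frac{\de t'}{t'}\;\leq\;\sup_M\lambda_{r_0}+C\,\overline m(r)\,r_0\log(1/r_0) \;, $$
with $C$ independent of $r_0$. Fixing $r_0$ small enough, we get $\overline m(r)\leq C+\frac12\overline m(r)$. Thus $m_t$ is uniformly bounded.

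It follows that $\Lambda_r\leq C$ and $\varepsilon_r\leq Cr\log(1/r)$, and \eqref{eq:comparison} gives (i). The error term in \eqref{eq:radial} is now integrable with respect to $s$, uniformly in $x$. This gives (ii) and the existence of $\lambda$. By the definition of $\Lambda_r$ and by \eqref{eq:comparison}, we have $\limsup\Lambda_r\leq\limsup m_r\leq C\lambda$, which proves (iii).

Finally, $m_r(x)\leq Cr+Cr\int_r^1t^{-2n}\,\tau(B(x,t))\,\de t$. So, if $\tau(B(x,t))=o(t^{2n-2})$, then $m_r(x)\to0$ and $\lambda(x)=0$. Hence $\tau$ has positive upper $(2n-2)$-density at every point of $E$, and (iv) follows from \cite[Theorem 6.9]{mattila}.
\end{proof}

\section{Closed currents and the set of positive Lelong numbers}\label{sec:lelong}
The negative part of $\theta+(\de\gamma_r)^{1,1}$ need not tend to zero on $E$, and a closed positive current may well have mass on $E$. The following theorem allows us to discard that mass.

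\begin{thm}\label{thm:key}
Let $T=\theta+(\de\gamma)^{1,1}$ be a positive current on the compact almost-complex manifold $(M,J)$, with $\theta$ smooth, and let $E$ be as in Proposition \ref{prop:lelong}. Let $S$ be a closed positive current of bi-dimension $(1,1)$, and set $S_0:=\mathbf{1}_{M\setminus E}\,S$. Then:
\begin{enumerate}
\item[(i)] $S_0$ is closed;
\item[(ii)] if $S\geq\omega^{n-1}$, then $S_0(\theta)\geq T\left(\omega^{n-1}\right)$.
\end{enumerate}
\end{thm}

\begin{proof}
Represent $S$ by a measure $\sigma$ as in \eqref{eq:sigma}. In this proof, the constants may also depend on $S$.

\smallskip
\emph{Step 1: an integral bound.} The restriction of \eqref{eq:formula} to $TM$ reads
\begin{equation}\label{eq:horizontal}
\theta+(\de\gamma_r)^{1,1}=p_r+O(\Lambda_r) \;.
\end{equation}
Since $S(\de\gamma_r)=0$, $p_r\geq0$ and $\Lambda_r\leq C$, we obtain
\begin{equation}\label{eq:L1}
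\int p_r(\xi,J\xi)\,\de\sigma\leq C \qquad\text{and then}\qquad \int\left|\de\gamma_r(\xi,J\xi)\right|\de\sigma\leq C \;.
\end{equation}

\smallskip
\emph{Step 2: an approximate Cauchy--Riemann equation.} Set $\alpha_r:=\de u_r-\partial_s\gamma_r$, a $1$-form on $M$. For a unit vector $\xi\in TM$, we have $\de\Gamma(\xi,\partial_s)=\alpha_r(\xi)$ and $\de\Gamma(\xi,\partial_\vartheta)=\de\lambda_r(\xi)$, whence
$$ 2\,(\de\Gamma)^{1,1}(\xi,\partial_\vartheta)=\de\lambda_r(\xi)-\alpha_r(J\xi) \;. $$
By \eqref{eq:formula} and by the Cauchy--Schwarz inequality for $P$,
\begin{equation}\label{eq:CR}
\left|\de\lambda_r(\xi)-\alpha_r(J\xi)\right|\leq2\sqrt{p_r(\xi,J\xi)\,R_r}+C\Lambda_r \;.
\end{equation}

For $L\geq1$, denote by a bar the average over $s\in[-2L,-L]$, and define the $1$-form $\eta$ by
$$ \eta(\xi):=\de\bar\lambda(\xi)-\bar\alpha(J\xi) \;. $$
By Proposition \ref{prop:lelong}(ii), we have $\bar R\leq C/L$. Averaging \eqref{eq:CR}, we get
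\begin{equation}\label{eq:eta}
\eta(\xi)^2+\eta(J\xi)^2\leq\frac CL\,\bar p(\xi,J\xi)+C\bar\Lambda^2 \;.
\end{equation}
Moreover, $\de\alpha_r=-\partial_s\,\de\gamma_r$, so that $\de\bar\alpha=\frac1L\left(\de\gamma_{e^{-2L}}-\de\gamma_{e^{-L}}\right)$. By \eqref{eq:L1},
\begin{equation}\label{eq:dalpha}
\int\left|\de\bar\alpha(\xi,J\xi)\right|\de\sigma\leq\frac CL \;.
\end{equation}

\smallskip
\emph{Step 3: the energy of the logarithm.} Fix $b\in(0,\frac12)$ and set $f:=\bar\lambda+b$. By Proposition \ref{prop:lelong}(i), $f\geq b/2$ for $L$ large. For a $1$-form $\beta$, write $|\beta|^2_\xi:=\beta(\xi)^2+\beta(J\xi)^2$. From $\bar\alpha(J\xi)=(\de f-\eta)(\xi)$ and $\bar\alpha(\xi)=-(\de f-\eta)(J\xi)$, we get
$$ (\de f\wedge\bar\alpha)(\xi,J\xi)=|\de f|^2_\xi-\de f(\xi)\,\eta(\xi)-\de f(J\xi)\,\eta(J\xi)\geq\tfrac12|\de f|^2_\xi-\tfrac12|\eta|^2_\xi \;. $$
Since $S$ vanishes on $\de(\bar\alpha/f)$, we have $S(f^{-2}\,\de f\wedge\bar\alpha)=S(f^{-1}\,\de\bar\alpha)$. Using \eqref{eq:L1}, \eqref{eq:eta} and \eqref{eq:dalpha}, we conclude that
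$$ \int|\de\log f|^2_\xi\,\de\sigma\;\leq\;\frac{C}{Lb}+\frac{C}{Lb^2}+C\int\frac{\bar\Lambda^2}{f^2}\,\de\sigma \;. $$
Let $L\to\infty$ with $b$ fixed. By Proposition \ref{prop:lelong}, $f\to\lambda+b$ and $\limsup\bar\Lambda\leq C\lambda$ at every point, with uniform bounds. By the reverse Fatou lemma,
\begin{equation}\label{eq:energy}
\limsup_{L\to\infty}\int|\de\log f|^2_\xi\,\de\sigma\;\leq\;C\int\frac{\lambda^2}{(\lambda+b)^2}\,\de\sigma\;\leq\;C \;,
\end{equation}
where $C$ does not depend on $b$.

\smallskip
\emph{Step 4: conclusion.} Let $\beta$ be a smooth $1$-form. As $S$ is closed, $S(\log f\cdot\de\beta)=-S(\de\log f\wedge\beta)$. Hence \eqref{eq:energy} and dominated convergence give
$$ \left|\int\log(\lambda+b)\,\de\beta(\xi,J\xi)\,\de\sigma\right|\leq C\,\sup_M|\beta| \;. $$
As $b\to0$, the quotient $\log(\lambda+b)/\log b$ stays bounded and tends to $\mathbf{1}_{M\setminus E}$ at every point. Dividing the last inequality by $|\log b|$, we therefore obtain $S_0(\de\beta)=0$. This is (i).

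Suppose now that $S\geq\omega^{n-1}$. Since $V(E)=0$, also $S_0\geq\omega^{n-1}$. Apply $S_0$ to \eqref{eq:horizontal} and use (i):
$$ S_0(\theta)\;\geq\;\int_Mp_r\wedge\omega^{n-1}-C\int\mathbf{1}_{M\setminus E}\,\Lambda_r\,\de\sigma \;. $$
The last integral tends to zero by Proposition \ref{prop:lelong}(i) and (iii). Thus (ii) follows from Lemma \ref{lemma:mass}.
\end{proof}

\section{The cone of the semi-K\"ahler metrics}\label{sec:cone}
\subsection{Existence}
We attach to the Hermitian form $\omega$ three numbers in $(0,+\infty]$, with the convention that $\inf\varnothing=+\infty$:
\begin{eqnarray*}
\mu_1&:=&\sup\left\{\int_M\psi\wedge\omega^{n-1}\st\psi=\omega+(\de\gamma)^{1,1}\geq0\ \text{ with }\gamma\text{ smooth}\right\}\;,\\[5pt]
\mu_2&:=&\inf\left\{S(\omega)\st S\text{ is a closed current of bi-dimension }(1,1),\ S\geq\omega^{n-1}\right\}\;,\\[5pt]
\mu_3&:=&\inf\left\{\int_M\Phi\wedge\omega\st\Phi\in\Zc,\ \Phi>\omega^{n-1}\right\}\;.
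\end{eqnarray*}

\begin{thm}\label{thm:mass}
Let $(M,J)$ be a compact almost-complex manifold of dimension $2n\geq4$, and let $\omega$ be a Hermitian form. Then $\mu_1=\mu_2=\mu_3$. In particular, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $(M,J)$ admits a semi-K\"ahler metric;
\item[(ii)] $(M,J)$ carries a closed, strictly positive current of bi-dimension $(1,1)$;
\item[(iii)] the smooth semi-positive forms $\omega+(\de\gamma)^{1,1}$ have bounded mass.
\end{enumerate}
\end{thm}

\begin{proof}
If $\psi$ and $\Phi$ are as in the definitions above, then $\int\psi\wedge\omega^{n-1}\leq\int\psi\wedge\Phi=\int\omega\wedge\Phi$. Hence $\mu_1\leq\mu_3$.

We prove that $\mu_2\leq\mu_1$, assuming $\mu_1$ finite. Set $a:=\mu_1-\int\omega^n\geq0$. On the continuous $(1,1)$-forms, consider the sub-linear functional $\nu(\psi):=\min\{t\geq0\st\psi\leq t\omega\}$. If $\gamma$ is smooth and $t>\nu((\de\gamma)^{1,1})$, then $\omega-t^{-1}(\de\gamma)^{1,1}\geq0$. It follows that
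$$ -\int_M(\de\gamma)^{1,1}\wedge\omega^{n-1}\leq a\,\nu\left((\de\gamma)^{1,1}\right) \;. $$
By the Hahn--Banach theorem, the left-hand side extends to a linear functional $S'\leq a\nu$ on all the continuous $(1,1)$-forms. Then $S'$ is a positive current of bi-dimension $(1,1)$, and $S'(\omega)\leq a$. The current $S:=S'+\omega^{n-1}$ is closed by construction, and $S(\omega)\leq\mu_1$.

We prove that $\mu_3\leq\mu_2$. Let $S\geq\omega^{n-1}$ be closed, let $a>S(\omega)$, and suppose that $\mu_3>a$. Consider the space of the pairs $(\Psi,u)$, with $\Psi$ a smooth $(n-1,n-1)$-form and $u\in\R$, endowed with the uniform norm. The open convex set $\{\Psi>\omega^{n-1},\ u<a\}$ does not meet the subspace $\left\{\left(\Phi,\int\Phi\wedge\omega\right)\st\Phi\in\Zc\right\}$. So there is a non-zero continuous functional $(\Psi,u)\mapsto T(\Psi)-tu$ which is positive on the former and vanishes on the latter. This means that
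$$ T\geq0\;,\qquad t\geq0\;,\qquad T\left(\omega^{n-1}\right)\geq ta\;,\qquad (T-t\omega)\lfloor_{\Zc}=0 \;. $$
By Lemma \ref{lemma:potential}, $T=t\omega+(\de\gamma)^{1,1}$. Theorem \ref{thm:key}, with $\theta=t\omega$, gives
$$ ta\leq T\left(\omega^{n-1}\right)\leq t\,S_0(\omega)\leq t\,S(\omega) \;. $$
Hence $t=0$ and $T(\omega^{n-1})=0$, so that $T=0$. This is a contradiction.

Finally, (i), (ii) and (iii) say, respectively, that $\mu_3$, $\mu_2$ and $\mu_1$ are finite.
\end{proof}

The advantage of condition (iii) is that it only involves smooth forms, which can be multiplied. We need the following well-known pointwise identity, which in the integrable case underlies the volume invariant of \cite{dinew-popovici}. If $\Omega'=\omega'+\beta+\bar\beta$, with $\omega'$ a Hermitian form and $\beta$ a complex form of type $(2,0)$, then
\begin{equation}\label{eq:pfaffian}
(\Omega')^n=\sum_{0\leq2j\leq n}\frac{n!}{(n-2j)!\,j!\,j!}\;(\omega')^{n-2j}\wedge\beta^j\wedge\bar\beta^j \;,
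\end{equation}
and every term of the sum is non-negative.

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $(M,J)$ be a compact almost-complex manifold of dimension $2n\geq4$, tamed by a symplectic form $\Omega$. Then $(M,J)$ admits a semi-K\"ahler form $\varphi$. Moreover, one can choose $\varphi$ in such a way that
$$ \varphi^{n-1}>\left(\Omega^{1,1}\right)^{n-1} \qquad\text{and}\qquad \int_M\varphi^{n-1}\wedge\Omega\;<\;\left(\frac{n}{n-1}\right)^{n-1}\int_M\Omega^n \;. $$
\end{thm}

\begin{proof}
Take $\omega:=\Omega^{1,1}$, and let $\psi=\omega+(\de\gamma)^{1,1}\geq0$ with $\gamma$ smooth. The $(1,1)$-component of $n\Omega+\de\gamma$ is the Hermitian form $(n-1)\omega+\psi$. By Stokes' theorem and \eqref{eq:pfaffian},
$$ n^n\int_M\Omega^n=\int_M(n\Omega+\de\gamma)^n\geq\int_M\left((n-1)\,\omega+\psi\right)^n\geq(n-1)^n\int_M\omega^n+n\,(n-1)^{n-1}\int_M\psi\wedge\omega^{n-1} \;. $$
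Therefore $\mu_1<\left(\frac n{n-1}\right)^{n-1}\int\Omega^n$. By Theorem \ref{thm:mass}, the same bound holds for $\mu_3$. So there is $\Phi\in\Zc$ such that $\Phi>\omega^{n-1}$ and $\int\Phi\wedge\Omega=\int\Phi\wedge\omega$ satisfies the stated inequality. Let $\varphi$ be the Hermitian form with $\varphi^{n-1}=\Phi$.
\end{proof}

For $n=2$, the form $\varphi$ is a $J$-compatible symplectic form, with $\varphi>\Omega^{1,1}$ and $[\varphi]\cdot[\Omega]<2\,[\Omega]^2$.

\begin{ex}\label{ex:sharp}
{\em For $n\geq3$, the conclusion cannot be ``almost-K\"ahler''.} The standard almost-complex structure of $\mathbb{S}^6$ has no compatible symplectic form on any open set \cite{bryant, lejmi}. Restricting to the slices, one sees that the same holds for $\mathbb{S}^6\times\C^{n-3}$. After a rescaling, a germ of this structure is $\mathcal{C}^0$-close to the constant one on a ball. Hence it can be inserted in a Darboux chart of any compact symplectic manifold $(M^{2n},\Omega)$, and extended to an $\Omega$-tamed structure $J$. Then $(M,J)$ is semi-K\"ahler by Theorem \ref{thm:main}, but it is not even locally almost-K\"ahler.

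{\em The hypothesis cannot be $\Kbt\neq\varnothing$.} If $\Omega$ tames $J$, then $[\Omega^{n-1}]\in\Kbt$. In the integrable case, the condition $\Kbt\neq\varnothing$ defines the strongly Gauduchon manifolds, and some of them are not balanced, see \cite{popovici}.
\end{ex}

\subsection{The cone}
We say that a positive current of bi-dimension $(1,1)$ is \emph{diffuse} if it has no mass on the Borel sets of finite $(2n-2)$-dimensional Hausdorff measure. For example, forms with $L^1$ coefficients are diffuse.

\begin{thm}\label{thm:cone}
Let $(M,J)$ be a compact almost-complex manifold of dimension $2n\geq4$. Then
$$ \Kbc=\left\{[S]\st S\text{ is a closed, strictly positive, diffuse current of bi-dimension }(1,1)\right\} \;. $$
\end{thm}

\begin{proof}
The inclusion $\subseteq$ is clear. Let $S$ belong to the class of currents on the right; rescaling it, we may assume that $S\geq\omega^{n-1}$. By Theorem \ref{thm:mass}, $\Kbc$ is a non-empty open convex cone in $H^{(n-1,n-1)}_J(M)_\R$. By Remark \ref{rem:annihilator}, $[S]$ lies in the same space.

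Suppose that $[S]\notin\Kbc$. By separation and Poincar\'e duality, there is a smooth closed $2$-form $Z$ which is positive on $\Kbc$ and satisfies $S(Z)\leq0$. The functional $\Phi\mapsto\int Z\wedge\Phi$ on $\Zc$ is positive on the positive forms, and $\Zc$ contains such a form. By M. Krein's extension theorem, the functional extends to a positive $(1,1)$-current $T\neq0$. By Lemma \ref{lemma:potential}, $T=Z^{1,1}+(\de\gamma)^{1,1}$. Since $S$ is diffuse, Proposition \ref{prop:lelong}(iv) gives $S_0=S$. By Theorem \ref{thm:key}, $S(Z)\geq T(\omega^{n-1})>0$, a contradiction.
\end{proof}

\begin{ex}
{\em The word ``diffuse'' cannot be dropped.} Let $(M,\omega)$ be the blow-up of $\C\mathbb{P}^n$ at a point, with a K\"ahler form, and let $F$ be a line in the exceptional divisor. For $j$ large, the closed, strictly positive current $\omega^{n-1}+j[F]$ has negative intersection with that divisor. Hence its class is not in $\Kbc$.
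\end{ex}

\section{Images and deformations}\label{sec:images}
Being balanced is known to descend along holomorphic submersions \cite{michelsohn} and along modifications \cite{alessandrini-bassanelli}. Since currents can be pushed forward, Theorem \ref{thm:mass} gives both results at once, for arbitrary surjections and without integrability.

\begin{thm}\label{thm:images}
Let $f\colon(M,J)\to(M',J')$ be a surjective pseudo-holomorphic map between compact connected almost-complex manifolds. If $(M,J)$ is semi-K\"ahler, for example if it is tamed by a symplectic form, then $(M',J')$ is semi-K\"ahler.
\end{thm}

\begin{proof}
Let $\dim M'=2n'$; we may assume that $n'\geq2$. Take a semi-K\"ahler form $\omega$ on $M$ and a Hermitian form $\omega'$ on $M'$. Then $S(\alpha):=\int_Mf^*\alpha\wedge\omega^{n-1}$ defines a closed current of bi-dimension $(1,1)$ on $M'$. We have $0\leq f^*\omega'\leq C\omega$. Hence, for every semi-positive $(1,1)$-form $\psi$ on $M'$, by Sard's theorem and integration along the regular fibres,
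$$ S(\psi)\;\geq\;c\int_Mf^*\left(\psi\wedge(\omega')^{n'-1}\right)\wedge\omega^{n-n'}\;\geq\;c\int_{y\in M'}\left(\int_{f^{-1}(y)}\omega^{n-n'}\right)\psi\wedge(\omega')^{n'-1} \;. $$
A regular fibre is a non-empty compact $J$-invariant submanifold. Its second fundamental form $\mathrm{II}$ satisfies $|\mathrm{II}(e,e)+\mathrm{II}(Je,Je)|\leq C|e|^2$, where $C$ only depends on the Levi-Civita derivative of $J$. So the regular fibres have uniformly bounded mean curvature, and the monotonicity formula \cite[\S17]{simon} bounds their volumes from below by a positive constant. (For $n=n'$, each of them contains at least one point.) Thus $S$ is strictly positive, and Theorem \ref{thm:mass} applies.
\end{proof}

Being tamed is an open condition in the $\mathcal{C}^0$-topology. Hence, by Theorem \ref{thm:main}, every almost-complex structure which is $\mathcal{C}^0$-close to a K\"ahler one admits a semi-K\"ahler metric. We conclude by noting that the metrics themselves can be deformed. In \cite[\S4]{angella-tomassini}, it is shown that $h^-_{J_t}$ need not be upper-semi-continuous in dimension greater than four, and conditions are sought under which closed invariant forms persist along a curve $\{J_t\}_t$. In degree $2n-2$, taming is such a condition.

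\begin{prop}\label{prop:deformations}
Let $\{J_t\}_t$ be a smooth curve of almost-complex structures on the compact manifold $M$, with $J_0$ tamed by a symplectic form. Then, for $t$ small, every closed $(n-1,n-1)$-form for $J_0$ extends to a smooth curve of closed $(n-1,n-1)$-forms for $J_t$. In particular, every semi-K\"ahler metric for $J_0$ extends to a smooth curve of semi-K\"ahler metrics, and $h^-_{J_t}$ is upper-semi-continuous at $t=0$.
\end{prop}

\begin{proof}
For $t$ small, the same symplectic form $\Omega$ tames $J_t$. If $\de\gamma$ is $J_t$-anti-invariant and non-zero, then the term $j=1$ of \eqref{eq:pfaffian} shows that $\int(\Omega+u\,\de\gamma)^n\to+\infty$ as $u\to+\infty$, contradicting Stokes' theorem.

Now let $D_t$ and $\Pi_t$ be the operators in the proof of Lemma \ref{lemma:potential}, for a smooth curve of Hermitian metrics. By the previous remark, $\ker D_t$ is the space of the harmonic $1$-forms, and so it has constant dimension. By \cite{kodaira-spencer}, the Green operator of $D_t^*D_t$, and hence $\Pi_t$, depends smoothly on $t$. Given a closed $(n-1,n-1)$-form $\Phi$ for $J_0$, let $\psi_t$ be the $(1,1)$-component of $*_0\Phi$ with respect to $J_t$. Define $\Phi_t$ as the image under $*_t$ of the first component of $\Pi_t(\psi_t,0)$. Then $\Phi_t$ is closed, it is of type $(n-1,n-1)$ for $J_t$, and $\Phi_0=\Phi$.

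Positivity is an open condition, which gives the statement on metrics. Moreover, $\dim H^{(n-1,n-1)}_{J_t}(M)_\R$ is lower-semi-continuous at $t=0$, and the last statement follows from Remark \ref{rem:annihilator}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alessandrini-bassanelli}
L. Alessandrini, G. Bassanelli, Modifications of compact balanced manifolds, {\em C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{320} (1995), 1517--1522.

\bibitem{angella-tomassini}
D. Angella, A. Tomassini, On the cohomology of almost-complex manifolds, {\em Int. J. Math.} \textbf{23} (2012), no.~2, 1250019.

\bibitem{bryant}
R. L. Bryant, On the geometry of almost complex $6$-manifolds, {\em Asian J. Math.} \textbf{10} (2006), 561--605.

\bibitem{buchdahl}
N. Buchdahl, On compact K\"ahler surfaces, {\em Ann. Inst. Fourier} \textbf{49} (1999), 287--302.

\bibitem{demailly}
J.-P. Demailly, Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection, in {\em Contributions to complex analysis and analytic geometry}, Aspects Math. E26, Vieweg, 1994, 105--126.

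\bibitem{dinew-popovici}
S. Dinew, D. Popovici, A generalised volume invariant for Aeppli cohomology classes of Hermitian-symplectic metrics, {\em Adv. Math.} \textbf{393} (2021), 108056.

\bibitem{donaldson}
S. K. Donaldson, Two-forms on four-manifolds and elliptic equations, in {\em Inspired by S. S. Chern}, Nankai Tracts Math. 11, World Scientific, 2006, 153--172.

\bibitem{elmir}
H. El Mir, Sur le prolongement des courants positifs ferm\'es, {\em Acta Math.} \textbf{153} (1984), 1--45.

\bibitem{gauduchon}
P. Gauduchon, Hermitian connections and Dirac operators, {\em Boll. Un. Mat. Ital. B (7)} \textbf{11} (1997), no.~2, suppl., 257--288.

\bibitem{harvey-lawson}
R. Harvey, H. B. Lawson, An intrinsic characterization of K\"ahler manifolds, {\em Invent. Math.} \textbf{74} (1983), 169--198.

\bibitem{kiselman}
C. O. Kiselman, Attenuating the singularities of plurisubharmonic functions, {\em Ann. Polon. Math.} \textbf{60} (1994), 173--197.

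\bibitem{kodaira-spencer}
K. Kodaira, D. C. Spencer, On deformations of complex analytic structures, III. Stability theorems for complex structures, {\em Ann. of Math.} \textbf{71} (1960), 43--76.

\bibitem{lamari}
A. Lamari, Courants k\"ahl\'eriens et surfaces compactes, {\em Ann. Inst. Fourier} \textbf{49} (1999), 263--285.

\bibitem{lejmi}
M. Lejmi, Strictly nearly K\"ahler $6$-manifolds are not compatible with symplectic forms, {\em C. R. Math. Acad. Sci. Paris} \textbf{343} (2006), 759--762.

\bibitem{li-zhang}
T.-J. Li, W. Zhang, Comparing tamed and compatible symplectic cones and cohomological properties of almost complex manifolds, {\em Comm. Anal. Geom.} \textbf{17} (2009), 651--683.

\bibitem{mattila}
P. Mattila, {\em Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{michelsohn}
M. L. Michelsohn, On the existence of special metrics in complex geometry, {\em Acta Math.} \textbf{149} (1982), 261--295.

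\bibitem{openai}
OpenAI, Taming implies compatibility on four-manifolds, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{popovici}
D. Popovici, Deformation openness and closedness of various classes of compact complex manifolds; examples, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{13} (2014), 255--305.

\bibitem{simon}
L. Simon, {\em Lectures on geometric measure theory}, Proc. Centre Math. Anal. 3, Australian National University, 1983.

\bibitem{siu}
Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, {\em Invent. Math.} \textbf{27} (1974), 53--156.

\bibitem{streets-tian}
J. Streets, G. Tian, A parabolic flow of pluriclosed metrics, {\em Int. Math. Res. Not.} \textbf{2010}, no.~16, 3101--3133.

\bibitem{sullivan}
D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, {\em Invent. Math.} \textbf{36} (1976), 225--255.

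\bibitem{twzz}
Q. Tan, H. Wang, J. Zhou, P. Zhu, On tamed almost complex four-manifolds, {\em Peking Math. J.} \textbf{5} (2022), 37--152.

\bibitem{taubes}
C. H. Taubes, Tamed to compatible: symplectic forms via moduli space integration, {\em J. Symplectic Geom.} \textbf{9} (2011), 161--250.

\bibitem{tomassini}
A. Tomassini, Some examples of non calibrable almost complex structures, {\em Forum Math.} \textbf{14} (2002), 869--876.

\end{thebibliography}

\end{document}
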